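\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\oT}{\overline{\mathcal T}}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\title{A shadow lemma and logarithm law for the Weil--Petersson geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a logarithm law for the Weil--Petersson geodesic flow on every moduli space of Riemann surfaces: along almost every geodesic, the shortest closed curve seen up to time $T$ has length $T^{-2/3+o(1)}$. More generally, we prove a Khinchin-type theorem for the approach to each boundary stratum, and to each point, of the Deligne--Mumford compactification. Both results come from a shadow lemma for visual measures near the strata. No rate of mixing is used.
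\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how deeply a typical Weil--Petersson geodesic enters the thin part of moduli space. We establish a \emph{shadow lemma} for small neighborhoods of the boundary strata, and deduce from it a \emph{Khinchin-type theorem} and a \emph{logarithm law} in the sense of Sullivan \cite{Sul}.

Let $\Sigma$ be a surface of genus $g$ with $p$ punctures, with $3g-3+p\geq1$. Its Teichm\"uller space $\T$ has real dimension $n=6g-6+2p$, and the moduli space $\M=\T/\Mod$ is the quotient by the mapping class group. The \emph{Weil--Petersson metric} on $\M$ is negatively curved and has finite volume. It is incomplete, and its completion is the Deligne--Mumford compactification $\oM$. A point of $\M$ is near the boundary exactly when its \emph{systole} $\sys$, the length of the shortest closed geodesic on the corresponding hyperbolic surface, is small.

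Let $m$ be the Liouville probability measure on $T^1\M$, let $\Phi_t$ be the geodesic flow, and let $\gamma_v$ be the geodesic with initial vector $v$. Almost every geodesic is defined for all time, and the flow is ergodic by a theorem of Burns--Masur--Wilkinson \cite{BMW}. So a typical geodesic comes arbitrarily close to the boundary, and one may ask how fast.

When $n=2$, Gadre--Matheus \cite{GM} found the exponent by using exponential mixing \cite{BMMW2}. In higher dimension their bounds are conditional on a rate of decay of correlations. We know of no such rate, and mixing is at best polynomial in that case \cite{BMMW1}. Our main results hold unconditionally, for every $\Sigma$.

\begin{theorem}[Logarithm law]\label{T:log}
For $m$-almost every $v$,
\[
\lim_{T\to\infty}\frac{1}{\log T}\,\log\Big(\min_{0\leq t\leq T}\sys(\gamma_v(t))\Big)=-\frac23 .
\]
\end{theorem}

\begin{theorem}[Khinchin-type theorem]\label{T:khin}
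Let $\psi:[0,\infty)\to(0,\infty)$ be non-increasing. For $m$-almost every $v$, the set of $t\geq0$ with $\sys(\gamma_v(t))\leq\psi(t)$ is unbounded if $\int_0^\infty\psi(t)^{3/2}\,dt=\infty$, and is bounded otherwise.
\end{theorem}

To our knowledge, Theorem \ref{T:khin} is new even for $n=2$. Measuring depth with the Teichm\"uller distance $d_{\mathrm{Teich}}$ on $\M$, we obtain the following counterpart of Masur's logarithm law for Teichm\"uller geodesics \cite{Mas93}, in which the constant is $1/2$.

\begin{corollary}\label{C:teich}
Fix $o\in\M$. For $m$-almost every $v$,
\[
\limsup_{t\to\infty}\frac{d_{\mathrm{Teich}}(o,\gamma_v(t))}{\log t}=\frac13 .
\]
\end{corollary}

\subsection{Approach to strata and to points}

The results above are special cases of a theorem on shrinking targets in $\oM$. Recall that a stratum of $\oM$ consists of the nodal surfaces of a fixed topological type.

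\begin{definition}\label{D:target}
A \emph{target} is a set $Z\subset\oM$ of one of the following two kinds, and $\nu$ is its \emph{exponent}:
\begin{enumerate}
\item[(i)] the closure of a stratum of surfaces with $k\geq1$ nodes, with $\nu=4k-1$;
\item[(ii)] a single surface with $k\geq0$ nodes, with $\nu=n+2k-1$.
\end{enumerate}
We denote by $\rho$ the Weil--Petersson distance to $Z$, and regard it also as a function on $\T$.
\end{definition}

\begin{theorem}\label{T:general}
Let $Z$ be a target with exponent $\nu$.
\begin{enumerate}
\item Let $\psi:[0,\infty)\to(0,\infty)$ be non-increasing. For $m$-almost every $v$, the set of $t\geq0$ with $\rho(\gamma_v(t))\leq\psi(t)$ is unbounded if $\int_0^\infty\psi(t)^\nu\,dt=\infty$, and is bounded otherwise.
\item Let $\eta>0$. For $m$-almost every $v$ and all sufficiently large $T$,
\[
\frac{1}{T(\log T)^{1+\eta}}\leq\min_{0\leq t\leq T}\rho(\gamma_v(t))^\nu\leq\frac{(\log T)^{1+\eta}}{T}.
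\]
\end{enumerate}
\end{theorem}

The convergence case of (1) and the first inequality of (2) follow from a volume estimate. The point of the theorem is that close approaches do occur as often as volume allows.

\subsection{The shadow lemma}

For $z\in\T$, let $S_z$ be the sphere of unit vectors at $z$ and let $\omega_z$ be its round probability measure, the \emph{visual measure}. We identify sets in $T^1\M$ with $\Mod$-invariant sets in $T^1\T$.

\begin{theorem}[Shadow lemma]\label{T:shadow}
Let $Z$ be a target with exponent $\nu$. There are a Borel set $\Omega\subset T^1\M$ with $m(\Omega)>0$ and constants $C_0\geq1$, $\eps_0>0$ with the following property. Let $z\in\T$, $T\geq3$ and $0<\eps\leq\eps_0$, and let $E\subset S_z$ be a Borel set with $\Phi_T(E)\subset\Omega$. Then there is an open set $V\subset S_z$ with
\[
\omega_z(V)\geq C_0^{-1}\eps^\nu\,\omega_z(E)
\]
such that every $\theta'\in V$ satisfies:
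\begin{enumerate}
\item[(a)] $\rho(\gamma_{\theta'}(t))\leq\eps$ for some $t\in[T,T+C_0]$;
\item[(b)] for some $\theta\in E$, we have $\rho(\gamma_{\theta'}(t))\geq\frac12\rho(\gamma_\theta(t))$ for all $t\in[0,T]$.
\end{enumerate}
\end{theorem}

The exponent has a simple origin. A ball of radius comparable to $\eps$ has cross-section $\eps^{n-1}$. If it lies at distance $\eps$ from a stratum, its shadow is compressed by a further factor $\eps^2$ for each pinched curve. Condition (b) allows us to arrange that the approach in (a) is the \emph{first} close one, and this takes the place of decay of correlations.

\subsection{Historical remarks}

The logarithm law for cusped hyperbolic manifolds is due to Sullivan \cite{Sul}. It was extended to geometrically finite manifolds by Stratmann--Velani \cite{SV} and to variable curvature by Hersonsky--Paulin \cite{HP}. Bray--Tiozzo \cite{BT} treated geometrically finite actions on Gromov hyperbolic spaces, with applications to Hilbert geometry, and Kim--Oh \cite{KO} have proved global shadow estimates in higher rank. A second line of work, including that of Kleinbock--Margulis \cite{KM} and \cite{GM}, derives such laws from rapid mixing. Polynomial mixing does not in general imply a logarithm law \cite{GRS}.

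We take our strategy from \cite{BT} and its predecessors \cite{Sul,SV}. One measures shadows in the thick part and inside the cusps separately, uses a Dirichlet-type theorem to find a cusp behind each thick shadow, and obtains the independence needed for Borel--Cantelli from disjointness. The hypotheses of \cite{BT} fail here: the completion of $\T$ is not locally compact, it is not Gromov hyperbolic when $n\geq6$ \cite{BF}, and we work with visual measures in place of a conformal density. We therefore replace the conformal factor by the Jacobian of the exponential map, and the counting of parabolic orbits by a Jacobi field estimate near the strata.

Our geometric input is Wolpert's expansions \cite{W08,W09,W12} and the curvature bounds of \cite{BMW}. The approximate Clairaut relation in Section \ref{S:strata} is also used in \cite{BMW,BMMW1,BMMW2}. Lemma \ref{L:dist} is a version of the standard distortion estimate of nonuniformly hyperbolic dynamics.

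\subsection{Structure of the paper}

Section \ref{S:WP} collects the facts we need about the Weil--Petersson metric. Section \ref{S:thick} concerns shadows along recurrent geodesics and contains the Dirichlet-type lemma. Section \ref{S:strata} gives the estimate near the strata, and Section \ref{S:proof} combines the two to prove Theorem \ref{T:shadow}. The Khinchin-type theorems and logarithm laws are derived in Section \ref{S:appl}.

\section{The Weil--Petersson metric}\label{S:WP}

Throughout, $d$ is the Weil--Petersson distance, $R$ the curvature tensor, $J$ the complex structure, and $\pi:T^1\T\to\T$ the projection. Geodesics have unit speed. We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$ with $C$ independent of $z$, $T$, $\eps$ and of the geodesic considered. We write $A\asymp B$ if $A\lesssim B\lesssim A$.

\subsection{The completion}

\begin{theorem}[\cite{Mas76,DW,W03}]\label{T:completion}
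The Weil--Petersson metric is K\"ahler and has negative sectional curvature. Moreover:
\begin{enumerate}
\item The completion $\oT$ is a $\mathrm{CAT}(0)$ space, and $\oT/\Mod=\oM$ is compact.
\item $\oT$ is the disjoint union of strata $\T_\sigma$ indexed by multicurves $\sigma$, with $\T_\emptyset=\T$. If $\sigma$ has $k$ components, then $\T_\sigma$ is convex and is a Riemannian manifold of dimension $n-2k$. Each point of $\T_\sigma$ has a neighborhood which meets only strata $\T_{\sigma'}$ with $\sigma'\subset\sigma$.
\item The geodesic from a point of $\oT$ to a point of $\T$ lies in $\T$, except possibly for its initial point.
\end{enumerate}
\end{theorem}

Let $\rho_\partial$ denote the distance to $\oT\smallsetminus\T$. Each set $\{\rho_\partial\geq b\}$ with $b>0$ is compact modulo $\Mod$, and by \cite{W03},
\begin{equation}\label{E:sys}
\rho_\partial\asymp\sys^{1/2}.
\end{equation}

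\subsection{Expansions near a stratum}

For a simple closed curve $\alpha$ with length function $\ell_\alpha$, put $r_\alpha:=(2\pi\ell_\alpha)^{1/2}$ and $e_\alpha:=\nabla r_\alpha$.

\begin{theorem}[Wolpert \cite{W08,W09,W12}]\label{T:wolpert}
Each $r_\alpha$ is convex along geodesics in $\T$. Every $q_0\in\T_\sigma$ is the center of a ball $U\subset\oT$ such that, for $\alpha\in\sigma$, the function $r_\alpha$ is continuous on $U$ and vanishes exactly on the strata whose multicurve contains $\alpha$. On $U\cap\T$, for $\alpha,\alpha'\in\sigma$ and unit vectors $X,Y$,
\begin{align}
\langle e_\alpha,e_{\alpha'}\rangle&=\delta_{\alpha\alpha'}+O(r_\alpha^3r_{\alpha'}^3),\label{E:metric}\\
\nabla_Xe_\alpha&=\frac{3}{r_\alpha}\langle X,Je_\alpha\rangle Je_\alpha+O(r_\alpha^3),\label{E:conn}\\
-\langle R(Y,X)X,Y\rangle&=\sum_{\alpha\in\sigma}\frac{6}{r_\alpha^2}\Big(\langle Y,Je_\alpha\rangle\langle X,e_\alpha\rangle-\langle Y,e_\alpha\rangle\langle X,Je_\alpha\rangle\Big)^2+O(1).\label{E:curv}
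\end{align}
\end{theorem}

Formula \eqref{E:curv} is stated in \cite{W12} in a frame, made of the vectors $e_\alpha,Je_\alpha$ for $\alpha\in\sigma$ and the gradients of the lengths of suitable curves disjoint from $\sigma$. The plane spanned by $e_\alpha,Je_\alpha$ has curvature $-3/(\pi\ell_\alpha)+O(\ell_\alpha)=-6/r_\alpha^2+O(r_\alpha^2)$, and all the other components of $R$ are bounded. The frame is uniformly nondegenerate, and $e_\alpha$, $Je_\alpha$ are orthogonal to its other members up to $O(r_\alpha^3)$. This gives the form above.

\subsection{The geodesic flow}

\begin{theorem}[Burns--Masur--Wilkinson \cite{BMW}]\label{T:BMW}
Almost every geodesic is defined for all time, and the flow preserves $m$ and is mixing. There is $\beta>0$ such that $\|R\|+\|\nabla R\|\lesssim\rho_\partial^{-\beta}$ on $\T$.
\end{theorem}

Mixing will be used only to apply Birkhoff's theorem to the ergodic maps $\Phi_{\pm1}$.

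\begin{lemma}\label{L:flux}
For a target with exponent $\nu$ and $0<\eps\leq1$,
\[
m\Big\{v:\min_{0\leq t\leq1}\rho(\gamma_v(t))\leq\eps\Big\}\lesssim\eps^\nu .
\]
The same bound holds for $\rho_\partial$, with $\nu=3$.
\end{lemma}

\begin{proof}
Near a point with $k'$ nodes, $\oM$ has an orbifold chart with coordinates $\tau_1,\dots,\tau_{k'}\in\mathbb C$ and $s\in\mathbb R^{n-2k'}$, in which the closed strata are unions of subspaces defined by the vanishing of some of the $\tau_i$. Put $u_i=|\log|\tau_i||^{-1/2}$ and $\vartheta_i=\arg\tau_i$. By Masur \cite{Mas76}, the metric is comparable to
\[
|ds|^2+\sum_i\big(du_i^2+u_i^6\,d\vartheta_i^2\big).
\]
Each condition $u_i\lesssim\eps$ thus contributes a factor $\eps^4$ to the volume. Covering $Z$ by finitely many charts, we find that $\{\rho\leq2\eps\}$ has volume $O(\eps^{4k})$ in case (i) and $O(\eps^{4k+n-2k})$ in case (ii). In both cases this is $O(\eps^{\nu+1})$.

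If $\rho(\gamma_v(t))\leq\eps$ for some $t\in[0,1]$, then $\rho\circ\gamma_v\leq2\eps$ on a subinterval of $[0,2]$ of length $\eps$. The bound follows by Fubini's theorem and invariance of $m$. Finally, $\rho_\partial$ is the minimum of the distances to finitely many targets of kind (i) with $k=1$.
\end{proof}

\subsection{Polar coordinates}

Fix $z\in\T$ and write $d_z=d(z,\cdot)$. The exponential map at $z$ is a diffeomorphism from its domain onto $\T$. Define the \emph{Jacobian} $j_z$ on $\T\smallsetminus\{z\}$ by
\[
d\vol=j_z(\gamma_\theta(t))\,dt\,d\omega_z(\theta).
\]
Along geodesics from $z$, the derivative of $\log j_z$ is $\Delta d_z$, the trace of the Hessian of $d_z$.

Let $P_t$ be the closest point projection of $\oT$ onto the closed ball of radius $t$ about $z$. It is $1$-Lipschitz. If $d_z(y)\geq t$, then $P_ty$ is the point of the segment $[z,y]$ at distance $t$ from $z$.

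Let $\gamma$ be a geodesic in $\T$ ending at $z=\gamma(L)$, let $E_1,\dots,E_n$ be a parallel orthonormal frame along it, and put $Q_i=-\langle R(E_i,\dot\gamma)\dot\gamma,E_i\rangle$. If $f_i$ are Lipschitz functions with $f_i(t)=1$ and $f_i(L)=0$, the second variation formula gives
\begin{equation}\label{E:index}
\Delta d_z(\gamma(t))\leq\sum_{i=1}^n\int_t^L\big(f_i'^2+f_i^2Q_i\big)\,ds .
\end{equation}
Taking the $f_i$ supported near $t$, and using convexity of $d_z$, we get for each $b>0$
\begin{equation}\label{E:lap}
0\leq\Delta d_z(y)\leq C(b)\qquad\text{if }\rho_\partial(y)\geq b\text{ and }d_z(y)\geq1 .
\end{equation}

\section{Shadows along recurrent geodesics}\label{S:thick}

From now on we fix a target $Z$ and put $h:=\min\{\rho,\rho_\partial\}$.

\subsection{Contraction}

Fix $b\in(0,1/4)$ so small that the \emph{thick part} $K:=\{\rho_\partial\geq20b\}$ carries more than half of the volume of $\M$. By cocompactness, the curvature on $\{\rho_\partial\geq10b\}$ is at most $-\kappa^2$ for some $\kappa>0$. Define $\lambda>0$ by $e^{2\lambda}=\cosh(\kappa b)$.

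\begin{lemma}\label{L:contract}
Let $z\in\T$ and $t\geq b$.
\begin{enumerate}
\item Let $W$ be a Jacobi field with $W(0)=0$ along a geodesic $\gamma$ from $z$. Then $|W|$ is non-decreasing. If $W$ is normal and $d(\gamma(t),K)\leq5b$, then $|W(t-b)|\leq e^{-2\lambda}|W(t)|$.
\item For each $D\geq1$ there is $c_D<1$ with the following property. If $\zeta$ is a smooth path in $\T$ of length $\Lambda\leq D$, which starts in $K$ and lies on the sphere of radius $t$ about $z$, then $P_{t-b}\circ\zeta$ has length at most $c_D\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $|W|$ is convex and vanishes at $0$, so it is non-decreasing. In the second case of (1), we have $|W|''\geq\kappa^2|W|$ on $[t-b,t]$, hence $|W(t)|\geq\cosh(\kappa b)|W(t-b)|$.

For (2), part (1) shows that the initial piece of $\zeta$ of length $\min\{\Lambda,b\}\geq b\Lambda/D$ is contracted by $e^{-2\lambda}$, and that the rest is not expanded.
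\end{proof}

\subsection{Bounded distortion}

\begin{definition}
A vector $v\in T^1\T$ is \emph{$N$-regular} if $\gamma_v$ is defined for all time, $\pi(v)\in K$, and for all $t\geq0$
\[
h(\gamma_v(-t))\geq\frac1{N(1+t)^2},\qquad \#\{i\in\mathbb Z\cap[1,t]:\gamma_v(-i)\in K\}\geq\frac t2-N .
\]
\end{definition}

Since $\nu\geq1$, Lemma \ref{L:flux} shows that almost every geodesic has $h>0$ at all times. Together with the Borel--Cantelli lemma and Birkhoff's theorem, it also shows that almost every vector based in $K$ is $N$-regular for some $N$. We fix $N$ for which the $N$-regular vectors have positive measure, and simply call them \emph{regular}.

\begin{lemma}\label{L:dist}
There is $\delta\in(0,b]$ with the following property. Let $v$ be regular, $T\geq3$, $z=\gamma_v(-T)$ and $x=\pi(v)$. If $d(x,y)\leq4\delta$, then
\begin{enumerate}
\item $d(P_tx,P_ty)\leq\frac12h(P_tx)$ for all $t\in[0,T]$;
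\item $j_z(y)\asymp j_z(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(y_u)_{u\in[0,1]}$ parametrize $[x,y]$ with constant speed. Let $\gamma_u$ be the geodesic from $z$ to $y_u$, restricted to $[0,t']$ where $t'=T-4\delta$. The field $W=\partial_u\gamma_u$ is a normal Jacobi field, with $W(0)=0$ and $|W(t')|\leq4\delta$. In particular $\gamma_u(t)$ is within $4\delta\leq4b$ of $\gamma_v(t-T)$. We apply Lemma \ref{L:contract}(1) at each time $T-i$ with $\gamma_v(-i)\in K$, and obtain
\begin{equation}\label{E:decay}
|W(t)|\leq C\delta e^{-\lambda(T-t)}\qquad(0\leq t\leq t'),
\end{equation}
with $C$ independent of $\delta$. For $t\in[t',T]$ we have $d(P_tx,P_ty)\leq4\delta$. As $h(P_tx)\geq N^{-1}(1+T-t)^{-2}$, part (1) holds once $\delta$ is small. Fix such a $\delta$.

Part (1), applied to each $y_u$, and Theorem \ref{T:BMW} give
\begin{equation}\label{E:poly}
\|R\|+\|\nabla R\|\lesssim(1+T-t)^{2\beta}\qquad\text{at }\gamma_u(t).
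\end{equation}
Choose an orthonormal frame at $z$, and let $(E_i)$ be its parallel transport along each $\gamma_u$. Let $Q_u(t)$ be the matrix of $Y\mapsto-R(Y,\dot\gamma_u)\dot\gamma_u$ in this frame. Then
\[
\|\partial_uQ_u\|\lesssim\|\nabla R\|\,|W|+\|R\|\Big(|W'|+\max_i|\nabla_uE_i|\Big).
\]
Here $|\nabla_uE_i(t)|\lesssim\int_0^t\|R\|\,|W|\,ds$, by the definition of curvature. Also $|W'(t)|\lesssim\max_I(1+\|R\|)|W|$ for any unit interval $I\subset[0,t']$ containing $t$, by the Jacobi equation. So \eqref{E:decay} and \eqref{E:poly} yield
\begin{equation}\label{E:dQ}
\|\partial_uQ_u(t)\|\lesssim e^{-\lambda(T-t)/2}.
\end{equation}

Let $A=A_u$ solve $A''=Q_uA$ with $A(0)=0$ and $A'(0)=\mathrm{Id}$. Then $\det A(t')$ is a dimensional constant times $t'j_z(\gamma_u(t'))$. Since $A^{\top}A'$ is symmetric, variation of constants gives
\[
\partial_uA(t')=A(t')\int_0^{t'}\Big(\int_t^{t'}A(s)^{-1}A(s)^{-\top}ds\Big)A(t)^{\top}\,\partial_uQ_u(t)\,A(t)\,dt .
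\]
Consequently
\[
\partial_u\log\det A(t')=\int_0^{t'}\tr\big(G(t)\,\partial_uQ_u(t)\big)\,dt,\qquad
G(t):=\int_t^{t'}\big(A(t)A(s)^{-1}\big)\big(A(t)A(s)^{-1}\big)^{\top}ds .
\]
By Lemma \ref{L:contract}(1), $\|A(t)A(s)^{-1}\|\leq1$ for $t\leq s$, so $\|G(t)\|\leq T-t$. By \eqref{E:dQ}, the derivative of $\log\det A(t')$ is bounded independently of $T$. Hence $j_z(P_{t'}y)\asymp j_z(P_{t'}x)$.

Finally, the radial segments from $P_{t'}x$ to $x$ and from $P_{t'}y$ to $y$ have length at most $8\delta$ and lie in $\{\rho_\partial\geq b\}$. Part (2) now follows from \eqref{E:lap}.
\end{proof}

\subsection{A Dirichlet-type lemma}

We next show that a translate of any given bounded set can be found behind the small ball of Lemma \ref{L:dist}.

\begin{lemma}\label{L:dirichlet}
Let $B\subset\oT$ be nonempty and bounded. There are $\varphi\in\Mod$, a constant $C$, and a compact set $\Omega_0\subset T^1\T$ of regular vectors, of positive Liouville measure, with the following property. If $v\in\Omega_0$, $T\geq3$, $z=\gamma_v(-T)$, and $y\in\oT$ satisfies $d(y,\varphi B)<1$, then
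\[
T+3\leq d_z(y)\leq T+C\qquad\text{and}\qquad d(P_Ty,\pi(v))\leq\delta .
\]
\end{lemma}

\begin{proof}
Let $D\geq\diam\oM+\diam B+1$ be an integer, and choose $M$ with $c_D^MD\leq\delta$. For almost every regular $v$ there is an integer $l\geq D+3$ such that $\gamma_v(i)\in K$ for at least $M$ integers $i\in[1,l-D]$. There is then a $\varphi\in\Mod$ such that the $1$-neighborhood of $\varphi B$ lies within distance $D$ of $\gamma_v(l)$. There are only countably many pairs $(l,\varphi)$, so one of them works for a set of regular vectors of positive measure. Let $\Omega_0$ be a compact subset of positive measure of this set.

Let $v,T,z,y$ be as in the statement. By density we may assume $y\in\T$. Every point of the segment $[\gamma_v(l),y]$ is at distance between $T+l-D$ and $T+l+D$ from $z$, which gives the first claim. The image of this segment under $P_{T+l-D}$ is a path of length at most $D$, lying on a sphere about $z$ and starting at $\gamma_v(l-D)$. Project it onto smaller and smaller spheres, down to radius $T$. Its length never increases, and by Lemma \ref{L:contract}(2) it is multiplied at least $M$ times by a factor at most $c_D$. The resulting path joins $\pi(v)$ to $P_Ty$.
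\end{proof}

\section{Estimates near the strata}\label{S:strata}

Choose a multicurve $\sigma$ with $k$ components and a point $q_0\in\T_\sigma$ as follows. In case (i) of Definition \ref{D:target}, $Z$ is the closure of the image of $\T_\sigma$, and $q_0$ is arbitrary. In case (ii), $q_0$ is a lift of $Z$. If $k=0$, all statements below about curves of $\sigma$ are vacuous.

Let $U$ be a ball about $q_0$ as in Theorem \ref{T:wolpert}. We take its radius $r_0\leq1$ so small that $U$ meets only strata $\T_{\sigma'}$ with $\sigma'\subset\sigma$, and that the Gram matrix of the $e_\alpha$ is within $1/2$ of the identity on $U\cap\T$. Since $U$ is convex, each $r_\alpha$ with $\alpha\in\sigma$ is $2$-Lipschitz on $U$.

In case (i), let $B$ be a compact ball in $\T_\sigma$ about $q_0$, of positive radius at most $r_0/10$. In case (ii), let $B=\{q_0\}$. In both cases $B$ projects into $Z$.

\subsection{Geodesics leaving a stratum}

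Let $\gamma$ be a geodesic in $U\cap\T$ and $\alpha\in\sigma$. Write $r=r_\alpha\circ\gamma$ and $w=\langle\dot\gamma,Je_\alpha\rangle$, so that $r'=\langle\dot\gamma,e_\alpha\rangle$. As $J$ is parallel, \eqref{E:conn} gives $w'=-3wr'/r+O(r^3)$, and
\begin{equation}\label{E:clairaut}
r''=\frac{3w^2}{r}+O(r^3),\qquad (r^3w)'=O(r^6),\qquad |\nabla_{\dot\gamma}Je_\alpha|\lesssim\frac{|w|}{r}+r^3 .
\end{equation}

\begin{lemma}\label{L:transverse}
There is $t_1\in(0,r_0/10]$ with the following property. If $c$ is a geodesic of length at least $1$ from a point of $B$ to a point of $\T$, then for $\alpha\in\sigma$
\[
r_\alpha(c(s))\geq\frac{r_\alpha(c(t_1))}{2t_1}\,s\qquad(0\leq s\leq2t_1).
\]
\end{lemma}

\begin{proof}
The function $r=r_\alpha\circ c$ is convex, vanishes at $0$, and is positive afterwards by Theorem \ref{T:completion}(3). So it is increasing, and $r(s)\leq2s$ for $s\leq r_0/2$. As $r^3w\to0$ when $s\to0$, \eqref{E:clairaut} gives $|r^3w|\lesssim sr^6$. Hence $|w|\lesssim r^3$ and $r''\lesssim r^3\lesssim s^2r$. Integrating twice,
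\[
r(t_1)\leq r'(0)t_1+Ct_1^4\,r(t_1).
\]
If $Ct_1^4\leq1/2$, then $r'(0)\geq r(t_1)/(2t_1)$. By convexity, $r(s)\geq r'(0)s$.
\end{proof}

\subsection{Growth of the Jacobian}

The next lemma accounts for the factor $\eps^2$ per pinched curve. Its leading constant has to be exact, since it becomes an exponent after integration.

\begin{lemma}\label{L:laplace}
Let $a_0>0$ and $0<\eps\leq t_1$. Let $\gamma:[\eps,L]\to\T$ be a geodesic ending at $z$, with $L>2t_1$. Suppose that for $s\in[\eps,2t_1]$ we have $\gamma(s)\in U$ and
\begin{equation}\label{E:linear}
a_0s/2\leq r_\alpha(\gamma(s))\leq4s\qquad\text{for all }\alpha\in\sigma .
\end{equation}
Then, with a constant depending on $a_0$,
\[
\Delta d_z(\gamma(t))\leq\frac{2k}{t}+O\Big(\frac{\eps}{t^2}+1\Big)\qquad(\eps\leq t\leq t_1).
\]
\end{lemma}

\begin{proof}
Put $\mu(s)=\eps/s^2+1$, and note that $\mu(s)\lesssim1/s$ on $[\eps,2t_1]$. Fix $\alpha\in\sigma$. At $s=\eps$ we have $r^3w=O(\eps^3)$, so \eqref{E:clairaut} and \eqref{E:linear} give
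\[
|w|\lesssim\eps^3s^{-3}+s^4,\qquad |r''|\lesssim\eps^6s^{-7}+s^3 .
\]
The function $sr'-r$ is $O(\eps)$ at $s=\eps$ and has derivative $sr''$. It is therefore $O(\eps+s^5)$. We conclude that
\begin{equation}\label{E:three}
\frac{r'}{r}=\frac1s+O(\mu),\qquad\frac wr=O(\mu),\qquad|\nabla_{\dot\gamma}Je_\alpha|=O(\mu).
\end{equation}

Fix $t\in[\eps,t_1]$. Choose a parallel orthonormal frame along $\gamma$ such that $E_1(t),\dots,E_k(t)$ span the same space as the vectors $Je_\alpha$ at $\gamma(t)$. By \eqref{E:curv} and \eqref{E:three},
\begin{equation}\label{E:Q}
Q_i(s)=6\sum_{\alpha\in\sigma}\Big(\frac{\langle E_i,Je_\alpha\rangle}{s}+O(\mu(s))\Big)^2+O(1).
\end{equation}
Let $\chi$ equal $1$ up to $t_1$, vanish from $2t_1$ on, and be affine in between. We use \eqref{E:index} with $f_i=(t/s)^2\chi$ for $i\leq k$, and $f_i=\chi$ for $i>k$.

\smallskip
\textbf{Case 1}: $i\leq k$. By \eqref{E:metric}, $\sum_\alpha\langle E_i,Je_\alpha\rangle^2\leq1+O(s^6)$. So \eqref{E:Q} gives $Q_i\leq6/s^2+O(\eps/s^3+1/s)$, and
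\[
\int_t^{2t_1}\big(f_i'^2+f_i^2Q_i\big)\,ds\leq\int_t^\infty\frac{(4+6)t^4}{s^6}\,ds+O(\mu(t))=\frac2t+O(\mu(t)).
\]

\smallskip
\textbf{Case 2}: $i>k$. Now $\langle E_i,Je_\alpha\rangle$ vanishes at time $t$. By \eqref{E:three}, it is $O(\int_t^s\mu)=O(\eps/t+s)$ at time $s\geq t$. So \eqref{E:Q} gives $Q_i\lesssim\eps^2/(ts)^2+1$, and the integral is $O(\eps^2/t^3+1)=O(\mu(t))$.

\smallskip
Summing over $i$ proves the lemma.
\end{proof}

\subsection{The shadow of a small neighborhood of $B$}

\begin{proposition}\label{P:cusp}
Let $K_0\subset\T$ be compact. There is $\eps_1>0$ with the following property. Suppose that $z\in\T$ and $T\geq3$ satisfy
\[
d_z(q)\geq T+3\quad\text{and}\quad P_Tq\in K_0\qquad\text{for all }q\in B,
\]
and put $j^*=\sup\{j_z(P_Ty):y\in\T,\ d(y,B)<1\}$. Then for $0<\eps\leq\eps_1$,
\[
\omega_z\big\{\theta\in S_z:\gamma_\theta\text{ meets the open }2\eps\text{-neighborhood of }B\big\}\gtrsim\eps^\nu/j^* .
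\]
\end{proposition}

\begin{proof}
Consider the segments $[q,x]$ with $q\in B$ and $x\in K_0$, and let $K_1$ be the set of their points at distance at least $t_1$ from $q$. Geodesics in a $\mathrm{CAT}(0)$ space depend continuously on their endpoints, so $K_1$ is compact. It lies in $\T$ by Theorem \ref{T:completion}(3). Hence $\rho_\partial$ and the $r_\alpha$ have a positive lower bound on $K_1$.

Let $q\in B$, and let $c$ be the geodesic from $q$ to $z$. It passes through $P_Tq\in K_0$, so $c(t_1)\in K_1$. By Lemma \ref{L:transverse}, there is $a_0\in(0,1]$, independent of $q$, $z$ and $T$, with
\[
r_\alpha(c(s))\geq a_0s\qquad(\alpha\in\sigma,\ 0\leq s\leq2t_1).
\]
Put $a=a_0/8$, and let $B_q$ be the open ball of radius $a\eps$ about $c(\eps)$. It lies within distance less than $2\eps$ of $q$. The $r_\alpha$ are positive on it, so it is contained in $\T$. As the curvature is negative, $\vol(B_q)\gtrsim\eps^n$.

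Let $y\in B_q$, and let $\gamma$ be the geodesic from $y$ to $z$, parametrized so that $\gamma(\eps)=y$. The distances from $z$ to $y$ and to $c(\eps)$ differ by at most $a\eps$, and the maps $P_t$ are $1$-Lipschitz. Therefore $d(\gamma(s),c(s))\leq2a\eps$ wherever both are defined. This implies \eqref{E:linear}, and Lemma \ref{L:laplace} gives
\[
\log j_z(y)-\log j_z(\gamma(t_1))=\int_\eps^{t_1}\Delta d_z(\gamma(t))\,dt\leq2k\log(1/\eps)+O(1).
\]
The part of $\gamma$ between $\gamma(t_1)$ and $P_Ty$ has bounded length and lies within $\eps$ of $K_1$. If $\eps_1$ is small, \eqref{E:lap} applies along it, and we obtain
\[
j_z(y)\lesssim\eps^{-2k}j_z(P_Ty)\leq\eps^{-2k}j^* .
\]
Let $V_q\subset S_z$ be the set of directions whose geodesics meet $B_q$. Each of them spends time at most $2a\eps$ in $B_q$. Computing $\vol(B_q)$ in polar coordinates, we get
\begin{equation}\label{E:oneball}
\omega_z(V_q)\gtrsim\eps^{n-1+2k}/j^* .
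\end{equation}
This proves the proposition in case (ii).

In case (i), pick $\alpha\in\sigma$. We claim that $V_q\cap V_{q'}\neq\emptyset$ implies $d(q,q')\lesssim\eps$. By symmetry, we may assume that the geodesic $\gamma$ from some $y\in B_q$ to $z$ has $\gamma(s)\in B_{q'}$ for some $s\geq\eps$. Then $r_\alpha(\gamma(s))\leq4\eps$. If $\eps_1<a_0t_1/4$, then by \eqref{E:linear} and convexity $r_\alpha\circ\gamma$ exceeds $4\eps$ from time $2t_1$ on. So $s\leq2t_1$, and \eqref{E:linear} gives $s\leq8\eps/a_0$. The claim follows.

Since $B$ is a ball in a manifold of dimension $n-2k$, we can thus choose $\gtrsim\eps^{-(n-2k)}$ points $q\in B$ with pairwise disjoint sets $V_q$. Adding up \eqref{E:oneball} over these points gives the exponent $(n-1+2k)-(n-2k)=4k-1$.
\end{proof}

\section{Proof of the shadow lemma}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{T:shadow}]
Apply Lemma \ref{L:dirichlet} to the set $B$ of Section \ref{S:strata}. Replacing $\sigma$, $q_0$, $U$ and $B$ by their images under $\varphi$, we may assume that $\varphi$ is the identity. Let $\Omega=\Mod\cdot\,\Omega_0$. Let $K_0$ be the closed $\delta$-neighborhood of $\pi(\Omega_0)$, which is a compact subset of $\T$.

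Fix $z$ and $T\geq3$. For $x\in\T$ and $r>0$, define the \emph{shadow}
\[
\mathcal O(x,r):=\{\theta\in S_z:\gamma_\theta(T)\text{ is defined and }d(\gamma_\theta(T),x)\leq r\}.
\]
Let $\theta\in S_z$ satisfy $\Phi_T\theta\in\Omega$, and put $x=\gamma_\theta(T)$. We prove two estimates at $x$. Both are invariant under $\Mod$, so we may assume $\Phi_T\theta\in\Omega_0$.

First, a geodesic with direction in $\mathcal O(x,3\delta)$ stays within $4\delta$ of $x$ during $[T,T+\delta]$. The ball of radius $4\delta$ about $x\in K$ has bounded volume, and $j_z\asymp j_z(x)$ on it by Lemma \ref{L:dist}(2). In polar coordinates this gives
\begin{equation}\label{E:upper}
\omega_z(\mathcal O(x,3\delta))\lesssim1/j_z(x).
\end{equation}

Second, Lemma \ref{L:dirichlet} shows that the hypotheses of Proposition \ref{P:cusp} hold, and together with Lemma \ref{L:dist}(2) it gives $j^*\lesssim j_z(x)$. Let $V_\theta$ be the open set of directions whose geodesics meet the open $\eps$-neighborhood of $B$. For small $\eps$ we obtain
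\begin{equation}\label{E:lower}
\omega_z(V_\theta)\gtrsim\eps^\nu/j_z(x).
\end{equation}
By Lemma \ref{L:dirichlet}, $V_\theta\subset\mathcal O(x,\delta)$, and every $\theta'\in V_\theta$ satisfies (a) if $C_0$ is large. By Lemma \ref{L:dist}(1), for $t\in[0,T]$ we have
\[
\rho(\gamma_{\theta'}(t))\geq\rho(\gamma_\theta(t))-\tfrac12h(\gamma_\theta(t))\geq\tfrac12\rho(\gamma_\theta(t)),
\]
which is (b).

Now let $E$ be as in the theorem. Choose a maximal family $(\theta_i)$ in $E$ for which the points $x_i=\gamma_{\theta_i}(T)$ are at mutual distance more than $3\delta$. It is countable. The shadows $\mathcal O(x_i,3\delta)$ cover $E$, while the shadows $\mathcal O(x_i,\delta)$ are pairwise disjoint. So $V=\bigcup_iV_{\theta_i}$ is a disjoint union, and \eqref{E:lower} and \eqref{E:upper} give
\[
\omega_z(V)\gtrsim\eps^\nu\sum_i\frac1{j_z(x_i)}\gtrsim\eps^\nu\,\omega_z(E).\qedhere
\]
\end{proof}

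\section{Applications of the shadow lemma}\label{S:appl}

Let $\Omega$, $C_0$ and $\eps_0$ be as in Theorem \ref{T:shadow}.

\subsection{First approaches}

The following inequality plays the part that quasi-independence plays in \cite{Sul,SV,BT}.

\begin{proposition}\label{P:first}
There is a constant $C_1$ with the following property. Let $\psi:[0,\infty)\to(0,\eps_0]$ be non-increasing, and let $i_0\geq3$ be an integer. For integers $i\geq i_0$ put
\[
A_i:=\{v:\rho(\gamma_v(t))>\psi(t)\text{ for all }t\in[i_0,i]\}.
\]
Then
\[
\sum_{i\geq i_0}\psi(i+C_0)^\nu\,m(A_i\cap\Phi_{-i}\Omega)\leq C_1 .
\]
\end{proposition}

\begin{proof}
Fix $z\in\T$. Apply Theorem \ref{T:shadow} with $T=i$, $\eps=\psi(i+C_0)/2$ and $E=E_i:=S_z\cap A_i\cap\Phi_{-i}\Omega$, and call the resulting set $V_i$. Let $\theta'\in V_i$. By (b), $\rho\circ\gamma_{\theta'}>\psi/2$ throughout $[i_0,i]$. By (a), $\rho\circ\gamma_{\theta'}\leq\psi/2$ somewhere in $[i,i+C_0]$. Hence $V_i\cap V_{i'}=\emptyset$ whenever $i'\geq i+C_0$, and
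\[
\sum_{i\geq i_0}\psi(i+C_0)^\nu\,\omega_z(E_i)\leq2^\nu C_0\sum_{i\geq i_0}\omega_z(V_i)\leq2^\nu C_0(C_0+1).
\]
Integrate this over $z$ in a fundamental domain for $\Mod$, with respect to normalized volume.
\end{proof}

\subsection{Khinchin theorem}

\begin{proof}[Proof of Theorem \ref{T:general}(1)]
Suppose first that $\int\psi^\nu<\infty$. By Lemma \ref{L:flux} and the Borel--Cantelli lemma, for almost every $v$ there are only finitely many integers $i\geq0$ with $\min_{[i,i+1]}\rho\circ\gamma_v\leq\psi(i)$. As $\psi$ is non-increasing, this gives the claim.

Suppose now that $\int\psi^\nu=\infty$. Replacing $\psi$ by $\min\{\psi,\eps_0\}$ preserves this, so we may assume $\psi\leq\eps_0$. Fix $i_0\geq3$ and let $A=\bigcap_{i\geq i_0}A_i$. Proposition \ref{P:first} gives
\[
\int_A\ \sum_{i\geq i_0}\psi(i+C_0)^\nu\,\mathbf 1_\Omega(\Phi_iv)\,dm(v)\leq C_1 .
\]
For almost every $v$, the integers $i$ with $\Phi_iv\in\Omega$ have density $m(\Omega)>0$. The sequence $\psi(i+C_0)^\nu$ is non-increasing and not summable, so summation by parts shows that the integrand is almost everywhere infinite. Thus $m(A)=0$. This holds for every $i_0$, which proves the claim.
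\end{proof}

\subsection{The logarithm law}

\begin{proof}[Proof of Theorem \ref{T:general}(2)]
Apply part (1) with $\psi(t)^\nu=1/(t(\log t)^{1+\eta})$ for large $t$. Since $\rho>0$ at all times along almost every geodesic, we get the first inequality.

For the second, let $T_l=2^l$ and define $\eps_l$ by $\eps_l^\nu=l^{1+\eta/2}/T_l$. Let $F_l$ be the set of $v$ such that
\[
\rho\circ\gamma_v>\eps_l\text{ on }[3,T_l]\qquad\text{and}\qquad\#\{i\in\mathbb Z\cap[3,T_l]:\Phi_iv\in\Omega\}\geq\tfrac12m(\Omega)T_l .
\]
For large $l$, apply Proposition \ref{P:first} with $i_0=3$ and the constant function $\psi=\eps_l$. It gives
\[
\eps_l^\nu\cdot\tfrac12m(\Omega)T_l\cdot m(F_l)\leq C_1,
\]
so $m(F_l)\lesssim l^{-1-\eta/2}$. Hence almost every $v$ lies in only finitely many $F_l$. By Birkhoff's theorem, almost every $v$ satisfies the second condition defining $F_l$ for all large $l$, so the first condition must fail for all large $l$. For $T_l\leq T<T_{l+1}$ and $l$ large, we conclude that
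\[
\min_{0\leq t\leq T}\rho(\gamma_v(t))^\nu\leq\frac{2\,l^{1+\eta/2}}{T}\leq\frac{(\log T)^{1+\eta}}{T}.\qedhere
\]
\end{proof}

\subsection{The systole}

We can now complete the proofs of the remaining statements in the introduction.

\begin{proof}[Proof of Theorems \ref{T:log} and \ref{T:khin}]
The function $\rho_\partial$ is the minimum of the distances to finitely many targets of exponent $3$. So both parts of Theorem \ref{T:general} hold for $\rho_\partial$, with $\nu=3$. By \eqref{E:sys} we have $\sys\asymp\rho_\partial^2$. Part (2) then gives Theorem \ref{T:log}. Part (1), applied to constant multiples of $\psi^{1/2}$, gives Theorem \ref{T:khin}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:teich}]
By Minsky's product regions theorem \cite{Min}, for $x\in\M$ we have
\[
d_{\mathrm{Teich}}(o,x)=\tfrac12\log\big(1/\sys(x)\big)+O(1).
\]
By Theorem \ref{T:log}, for almost every $v$ the maximum of $d_{\mathrm{Teich}}(o,\gamma_v(t))$ over $0\leq t\leq T$ is $(\frac13+o(1))\log T$. This implies the corollary.
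\end{proof}

\end{document}
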